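\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\nbdc}{\mathrm{nbdc}}

\begin{document}

\title[Expansions of $e$ in integer bases]{The expansion of $e$ in an integer base has superlinear complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $b\ge 2$ be an integer and $\xi$ a real number, and let $p(n,\xi)$ be the number of distinct blocks of length $n$ in the base-$b$ expansion of $\xi$. We prove that $p(n,e)/n$ tends to infinity. In particular, no finite automaton generates the digits of $e$. The same holds for every real transcendental number which is algebraic over $\Q(e^\beta)$ for some algebraic $\beta\ne0$. Further, for rational $\beta\neq 0$ and large $n$ we show that the first $n$ digits of $e^\beta$ contain at least $(\log n)(\log\log n)/2500$ digit changes. The first result is the analogue for the exponential function of the theorem of Adamczewski and Bugeaud on algebraic numbers. It improves the linear lower bounds of Adamczewski and of Bugeaud and Kim.
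\end{abstract}

\maketitle

\section{Introduction}

Let $b\ge2$ be an integer and $\xi$ a real irrational number. Denote by $p(n,\xi)$ the number of distinct blocks of $n$ consecutive digits in the base-$b$ expansion of $\xi$. One expects $p(n,\xi)=b^n$ for the classical constants, whereas irrationality alone gives only $p(n,\xi)\ge n+1$. For algebraic $\xi$, Ferenczi and Mauduit \cite{FM} proved in 1997 that $p(n,\xi)-n$ tends to infinity. Ten years later, Adamczewski and Bugeaud \cite{AB} deduced from the $p$-adic Subspace Theorem that
\begin{equation}\label{eq:goal}
\lim_{n\to\infty}\frac{p(n,\xi)}{n}=\infty .
\end{equation}
A sequence generated by a finite automaton has complexity $O(n)$, by a theorem of Cobham \cite{Cob}. Hence no automaton generates the digits of an algebraic irrational number.

Much less has been proved for $e$. Adamczewski \cite{Ad} showed that $p(n,e)-n$ tends to infinity. Bugeaud and Kim \cite{BK} showed that the lower and upper limits of $p(n,e)/n$ are at least $8/7$ and $7/6$, respectively; see \cite{BKK} for a refinement. These results use only that $e$ has irrationality exponent $2$. That property cannot give \eqref{eq:goal}, since the Thue--Morse number has it too \cite{BuTM}.

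The situation is similar for the number of digit changes among the first $n$ digits. For algebraic irrational numbers, Bugeaud and Evertse \cite{BE} obtained the lower bound $(\log n)^{3/2-o(1)}$. For $e$, the irrationality exponent yields only a constant multiple of $\log n$; compare \cite{BBCP}. The recent proof that $\pi$ has irrationality exponent $2$ \cite{OAI} has led to an analogue of Ridout's theorem for $\pi$ \cite{Rpi1,Rpi2}. It relies on the fact that one approximation to a logarithm gives approximations of almost the same height to many of its multiples. The powers of $e$ have no such property.

In this paper we prove \eqref{eq:goal} for $e$, and for a class of numbers which also contains $e^{\sqrt2}$, $\sin 1$, $\tan 1$ and $e+\sqrt2$. We also show that the number of digit changes of each of these numbers grows faster than any multiple of $\log n$.

\section{Main results}

\subsection{Notation}\label{sec:notation}
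Throughout the paper, $b\ge2$ is an integer and $\beta$ is a non-zero complex algebraic number of degree $\delta$. We fix a positive integer $u$ such that $u\beta$ is an algebraic integer. We write $x_+=\max(x,0)$, and $\ord_a f$ for the order of vanishing of $f$ at $a$.

For a real irrational number $\xi$ write
$$
\xi=\lfloor\xi\rfloor+\sum_{i\ge1}a_ib^{-i},\qquad a_i\in\{0,1,\dots,b-1\},
$$
and put
\begin{align*}
p(n,\xi)&=\#\{a_{i+1}\cdots a_{i+n}: i\ge0\},\\
\nbdc(n,\xi)&=\#\{1\le i\le n: a_i\ne a_{i+1}\}.
\end{align*}
We call $i$ a \emph{change} of $\xi$ if $a_i\ne a_{i+1}$. The rational number
$$
r(n)=\lfloor\xi\rfloor+\sum_{i\le n}a_ib^{-i}+\frac{a_{n+1}}{(b-1)b^n}
$$
is obtained by repeating the digit $a_{n+1}$ forever. By telescoping,
\begin{equation}\label{eq:changes}
\xi=r(n)+\sum_{i>n}\frac{a_{i+1}-a_i}{b-1}\,b^{-i}.
\end{equation}

\subsection{Bounding the complexity}

\begin{theorem}\label{T_complexity}
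Let $\xi$ be a real transcendental number which is algebraic over $\Q(e^\beta)$. Then
$$
\lim_{n\to\infty}\frac{p(n,\xi)}{n}=\infty .
$$
In particular, the base-$b$ expansion of $\xi$ is not generated by a finite automaton.
\end{theorem}

For such a number $\xi$, the number $e^\beta$ is algebraic over $\Q(\xi)$. So Theorem~\ref{T_complexity} is the case $r=1$ of the following extension of the Hermite--Lindemann theorem.

\begin{theorem}\label{T_HL}
Let $\xi_1,\dots,\xi_r$ be real irrational numbers with
$$
\liminf_{n\to\infty}\ \frac1n\max_{1\le i\le r}p(n,\xi_i)<\infty .
$$
Then $e^\beta$ is transcendental over $\Q(\xi_1,\dots,\xi_r)$.
\end{theorem}

We note that the hypothesis concerns only an infinite set of lengths $n$, which may be arbitrarily sparse.

The proof does not use the Subspace Theorem. If $p(n,\xi)\le Cn$, then $\xi$ is a series in sparse powers of $1/b$, whose coefficients are taken from a list of boundedly many rational numbers of logarithmic height $O(n)$. The monomials in these quantities span spaces of subexponential growth. Hence one of these spaces is enlarged only by a bounded factor when it is multiplied by many powers of $\xi$. We use it as the space of coefficients of an auxiliary exponential polynomial.

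Several ingredients are classical. The auxiliary function and the use of its Wronskian belong to the method of Siegel and Shidlovskii \cite{Shid}. Imposing many simultaneous vanishing conditions is in the spirit of Chudnovsky's graded Pad\'e approximations \cite{Chud}. Bounding the multiplicity of a zero of a Wronskian by its height is the idea of Roth's lemma \cite{Roth}. Dimension counts along a filtration were used by Corvaja and Zannier \cite{CZ}. The decomposition of a word of low complexity along its special factors is standard; see Ferenczi \cite{Fer}.

\subsection{Bounding the number of digit changes}

The same argument gives the following result.

\begin{theorem}\label{T_changes}
Let $\xi$ be as in Theorem~\ref{T_complexity}. Then $\nbdc(n,\xi)/\log n$ tends to infinity.
\end{theorem}

For $\xi=e^\beta$ with rational $\beta$ we obtain an explicit rate. Here we use several approximations of separated heights, as in the work of Roth \cite{Roth} and Ridout \cite{Rid}.

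\begin{theorem}\label{T_rate}
Let $\beta$ be a non-zero rational number. There is a number $n_0$, depending only on $\beta$ and $b$, such that
$$
\nbdc(n,e^\beta)\ge\frac{(\log n)(\log\log n)}{2500}\qquad\text{for all } n\ge n_0 .
$$
\end{theorem}

We remark that at least $(\nbdc(n,\xi)-1)/2$ of the first $n$ digits are non-zero. So Theorems~\ref{T_changes} and~\ref{T_rate} also bound the number of non-zero digits from below.

\section{Auxiliary results}

\subsection{Some classical facts}

\begin{lemma}\label{L_Siegel}
Consider a system of at most $J/2$ homogeneous linear equations in $J\ge1$ unknowns, with integer coefficients of absolute value at most $A$, where $A\ge1$. Then it has a non-zero integer solution whose entries have absolute value at most $JA$.
\end{lemma}

\begin{proof}
This is Siegel's lemma; see \cite[Lemma 2.9.1]{BG}.
\end{proof}

\begin{lemma}\label{L_FW}
If a word of length at least $g_1+g_2$ has periods $g_1$ and $g_2$, then it has period $\gcd(g_1,g_2)$.
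\end{lemma}

\begin{proof}
See Fine and Wilf \cite{FW}.
\end{proof}

\begin{lemma}\label{L_measure}
If $\beta$ is rational, then $e^\beta$ has irrationality exponent $2$.
\end{lemma}

\begin{proof}
See Bundschuh \cite{Bund}.
\end{proof}

\subsection{Exponential polynomials}

For an integer $N\ge2$ and a real number $H\ge1$, let $\cA(N,H)$ be the set of polynomials
$$
A(z)=\sum_{k=0}^N\alpha_k\frac{z^k}{k!},\qquad \alpha_k\in\Z,\quad|\alpha_k|\le H .
$$
For such a polynomial, the $t$-th derivative of $A(z)e^{j\beta z}$ at $0$ is
\begin{equation}\label{eq:derivative}
\sum_{k\le \min(t,N)}\binom tk\alpha_k(j\beta)^{t-k}.
\end{equation}
In the next two lemmas $L\ge1$ is an integer, and
$$
f_\nu(z)=A_\nu(z)e^{j_\nu\beta z}\qquad(\nu=1,\dots,\rho),
$$
where $A_\nu\in\cA(N,H)$ and $j_\nu\in\{0,1,\dots,L\}$.

\begin{lemma}\label{L_small}
Let $G=\sum_\nu c_\nu f_\nu$ with $c_\nu\in\C$, and let $T\ge0$ be an integer with $\ord_0G\ge T$. Put $\Lambda=1+L|\beta|$. Then for every integer $\tau\ge0$ and every real $\sigma\ge1$ we have
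$$
|G^{(\tau)}(1)|\le H\Big(\sum_\nu|c_\nu|\Big)\Lambda^{\max(T,\tau)}e^{\Lambda+\sigma}\sigma^{\tau-T}.
$$
\end{lemma}

\begin{proof}
By \eqref{eq:derivative}, $|G^{(t)}(0)|\le H\Lambda^t\sum_\nu|c_\nu|$. Put $T'=\max(T,\tau)$. Then
$$
G^{(\tau)}(1)=\sum_{t\ge T'}\frac{G^{(t)}(0)}{(t-\tau)!},\qquad
\sum_{t\ge T'}\frac{\Lambda^t}{(t-\tau)!}\le\frac{\Lambda^{T'}e^\Lambda}{(T'-\tau)!}.
$$
Finally, $1/(T'-\tau)!\le e^\sigma\sigma^{\tau-T'}\le e^\sigma\sigma^{\tau-T}$.
\end{proof}

In the following zero estimate, the coefficients of the linear combinations are arbitrary complex numbers.

\begin{lemma}\label{L_zero}
Suppose that $f_1,\dots,f_\rho$ are linearly independent over $\C$. Let $V$ be a subspace of their complex span such that $\ord_1f\ge w$ for all $f\in V$. Then
$$
(w-\rho)\dim V\le c_1\rho\,\frac{\log H+N+\rho\log(2L)}{\log N},
$$
where $c_1$ depends only on $\beta$.
\end{lemma}

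\begin{proof}
The Wronskian of $f_1,\dots,f_\rho$ is the product of a function without zeros and the non-zero polynomial
$$
D(z)=\det\Big(u^i\Big(\frac{d}{dz}+j_\nu\beta\Big)^iA_\nu(z)\Big)_{0\le i<\rho,\ 1\le\nu\le\rho}.
$$
Computing the Wronskian in a basis which contains a basis of $V$, we get
\begin{equation}\label{eq:ordD}
\ord_1D\ge(w-\rho)\dim V .
\end{equation}

Each entry of the matrix has the form $\sum_{k\le N}\alpha'_kz^k/k!$. Here the $\alpha_k'$ are algebraic integers of $\Q(\beta)$ whose conjugates have modulus at most $H(c_2L)^\rho$, with $c_2=c_2(\beta)\ge1$. The exponent of a prime $\ell$ in $k!$ is at most $k/(\ell-1)$. Hence the coefficient of $z^t$ in $D$ becomes an algebraic integer when it is multiplied by
$$
Q_t=\prod_{\ell\le N}\ell^{\lfloor t/(\ell-1)\rfloor},
$$
the product being over primes. By Mertens' estimate, $Q_t\le R^t$, where $R=c_3N$ and $c_3\ge1$ is absolute.

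On the circle $|z|=R$, the polynomial $D$ and all its conjugates are bounded by
$$
\Omega=\rho!\,\big(H(c_2L)^\rho e^R\big)^\rho .
$$
Let $\gamma z^t$ be the lowest non-zero term of $D$. By Cauchy's inequality, all conjugates of the non-zero algebraic integer $Q_t\gamma$ have modulus at most $\Omega$. Therefore $|\gamma|R^t\ge|Q_t\gamma|\ge\Omega^{1-\delta}$. On the other hand, Jensen's formula for $D(z)/z^t$ gives $|\gamma|R^tR^{\ord_1D}\le\Omega$. So $\ord_1D\le\delta\log\Omega/\log N$, and the lemma follows from \eqref{eq:ordD}.
\end{proof}

\section{Preparations for proving Theorems \ref{T_HL} and \ref{T_changes}}

\subsection{Expandable numbers}

Let $\cN$ be an infinite set of positive integers, and fix a non-principal ultrafilter on $\cN$. In this section and the next, we work with complex sequences $y=(y_n)_{n\in\cN}$ and identify two sequences if they agree on a set in the ultrafilter. The classes form a field containing $\C$. Limits of such sequences, the symbol $o(\cdot)$ and the words ``almost all $n$'' refer to the ultrafilter. This language goes back to Robinson and Roquette \cite{RR}; see \cite[Section 2]{Bac} for a recent use. Put
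$$
v(y)=-\lim\frac{\log|y_n|}{n\log b}\in[-\infty,\infty].
$$
The elements with $v(y)\ge0$ form a ring, on which $v(yy')=v(y)+v(y')$ and $v(y+y')\ge\min(v(y),v(y'))$.

Let $\cK$ be the subfield consisting of the sequences of rational numbers of logarithmic height $o(n)$. Then $v$ vanishes on $\cK^*$ and on $\C^*$.

A \emph{frame} consists of the following data.
\begin{enumerate}
\item[(i)] Finitely many sequences $B_1,\dots,B_D$ of rational numbers in $[0,1]$, and a number $c>0$, such that $B_{1,n},\dots,B_{D,n}$ have a common denominator $q_n\le b^{cn}$.
\item[(ii)] A finite or countable family of sequences $x_j=(b^{-e_{j,n}})_n$, with integers $e_{j,n}\ge0$, such that $0<v(x_j)<\infty$ and
$$
\sum_je^{-v(x_j)/\Delta}<\infty\qquad\text{for every }\Delta>0.
$$
\end{enumerate}
A \emph{monomial} is a finite formal product $\prod_a B_a^{\lambda_a}\prod_j x_j^{\mu_j}$ with non-negative integer exponents. Its \emph{degree} is $\sum\lambda_a$ and its \emph{weight} is $\sum\mu_jv(x_j)$. The value $y$ of a monomial of weight $t$ satisfies $v(y)\ge t$.

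For real $t$ and integers $M\ge0$, let $W(t,M)$ be the $\cK$-vector space spanned by the values of the monomials of weight at most $t$ and degree at most $M$. Put
$$
d(t,M)=\dim_{\cK}W(t,M),
$$
so that $d(t,M)=0$ for $t<0$. We do not assume that the monomials are linearly independent.

A real number $\xi$ is \emph{expandable} in the frame if for every $t\ge0$ there is $y\in W(t,1)$ with $v(\xi-y)\ge t$.

\begin{lemma}\label{L_product}
Let $\xi_1,\dots,\xi_r$ be expandable in the same frame. Let $P\in\Q[X_1,\dots,X_r]$ have total degree at most $E$, and let $y$ be the value of a monomial of degree at most $M$. Then for every $U\ge0$ there is $y'\in W(U,M+E)$ with
$$
v\big(P(\xi_1,\dots,\xi_r)y-y'\big)\ge U .
$$
\end{lemma}

\begin{proof}
Replace each $\xi_i$ by its approximation in $W(U,1)$, expand, and discard the monomials of weight greater than $U$. Both steps change the value by an element with $v\ge U$.
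\end{proof}

\begin{lemma}\label{L_growth}
Let $E\ge1$ be an integer. There is a number $M_0$, depending only on $D$ and $E$, with the following property. For every $\Delta>0$ there are $t_0\ge0$ and an integer $M$ with $0\le M\le M_0$ such that, with $d=d(t_0,M)$, we have for all real $t$
$$
d(t,M)\le d\,e^{(t-t_0)/\Delta},\qquad d(t,M+E)\le2d\,e^{(t-t_0)/\Delta}.
$$
\end{lemma}

\begin{proof}
We have $d(t,M)\le(M+1)^Dd(t,0)$, and counting monomials gives
$$
d(t,0)\le e^{t/(2\Delta)}\prod_j\big(1-e^{-v(x_j)/(2\Delta)}\big)^{-1}.
$$
The product converges by (ii). Hence the function
$$
\psi(t,M)=d(t,M)\,e^{-t/\Delta}\,2^{-M/E}\qquad(t\ge0,\ M\ge0)
$$
tends to $0$ as $t+M\to\infty$. Only finitely many weights lie below any given bound, and $\psi(\cdot,M)$ decreases between consecutive weights. So $\psi$ attains its maximum at some point $(t_0,M)$. The two inequalities follow from this maximality. Moreover, $\psi(t_0,M)\ge\psi(t_0,0)$ gives $2^{M/E}\le(M+1)^D$. This bounds $M$ in terms of $D$ and $E$ only.
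\end{proof}

\subsection{The transcendence argument}

\begin{proposition}\label{P_main}
Let $\xi_1,\dots,\xi_r$ be expandable in the same frame. Then $e^\beta$ is transcendental over $\Q(\xi_1,\dots,\xi_r)$.
\end{proposition}

\begin{proof}
Write $\boldsymbol\xi=(\xi_1,\dots,\xi_r)$ and $\theta=e^{-\beta}$. Suppose on the contrary that
$$
P(\boldsymbol\xi)\theta^g=\sum_{l=0}^{g-1}P_l(\boldsymbol\xi)\theta^l,\qquad P(\boldsymbol\xi)\ne0,
$$
where $g\ge1$, and $P$ and the $P_l$ are polynomials over $\Q$ of degree at most $E_0$, with $E_0\ge1$.

\smallskip
\emph{Step 1: the parameters.} Put
$$
\eta=\frac1{4\delta},\qquad L=\frac{24\delta g}{\eta^2},\qquad E=E_0L .
$$
Multiplying repeatedly by $P(\boldsymbol\xi)\theta$, we find polynomials $P_{jl}$ over $\Q$ of degree at most $E$ such that
\begin{equation}\label{eq:powers}
P(\boldsymbol\xi)^L\theta^j=\sum_{l=0}^{g-1}P_{jl}(\boldsymbol\xi)\theta^l\qquad(0\le j\le L).
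\end{equation}
Take $M_0$ from Lemma~\ref{L_growth} and put $\Delta=2\delta cM_0+1$. Let $t_0$, $M$ and $d$ be given by that lemma, and put $U=t_0+\Delta$. None of these numbers depends on $n$.

Extend a basis of $W(t_0-\eta\Delta,M)$ to a basis of $W(t_0,M)$ by values $y_1,\dots,y_s$ of monomials. These are linearly independent over $\cK$, have degree at most $M$, and have weights in $(t_0-\eta\Delta,t_0]$. By Lemma~\ref{L_growth},
\begin{equation}\label{eq:s}
s\ge(1-e^{-\eta})d\ge\eta d/2 .
\end{equation}

Next, choose a basis $(y'_\nu)$ of $W(U,M+E)$ greedily among the values of monomials, in order of increasing weight. Let $t_\nu$ be the weight belonging to $y'_\nu$. For $t\le U$, exactly $d(t,M+E)$ of the $t_\nu$ are at most $t$. So Lemma~\ref{L_growth} gives
\begin{equation}\label{eq:count}
\sum_\nu(U-t_\nu)=\int_0^Ud(t,M+E)\,dt\le2e\,d\Delta<6d\Delta .
\end{equation}
By Lemma~\ref{L_product} we may write
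\begin{equation}\label{eq:expand}
P_{jl}(\boldsymbol\xi)y_i=\sum_\nu c_{ijl\nu}y'_\nu+\varepsilon_{ijl},\qquad c_{ijl\nu}\in\cK,\quad v(\varepsilon_{ijl})\ge U .
\end{equation}
We fix representatives for which \eqref{eq:expand} holds for every $n$, and from now on omit the index $n$.

\smallskip
\emph{Step 2: the auxiliary function.} For large $n\in\cN$ put
$$
\sigma=\frac{n\log b}{\log n},\qquad N=\lfloor\eta\Delta\sigma\rfloor,\qquad T_\nu=\lfloor(U-t_\nu)\sigma\rfloor .
$$
Thus $\sigma=o(n)$ and $\sigma\log\sigma=(1+o(1))n\log b$. We seek integers $\alpha_{ijk}$, not all zero, such that with
$$
A_{ij}(z)=\sum_{k=0}^N\alpha_{ijk}\frac{z^k}{k!},\qquad
G_{l\nu}(z)=\sum_{i=1}^s\sum_{j=0}^Lc_{ijl\nu}A_{ij}(z)e^{j\beta z}
$$
we have $\ord_0G_{l\nu}\ge T_\nu$ for all $l$ and $\nu$.

Write these conditions in the basis $1,u\beta,\dots,(u\beta)^{\delta-1}$ of $\Q(\beta)$. By \eqref{eq:count} we obtain at most $6\delta gd\Delta\sigma$ linear equations over $\Q$. By \eqref{eq:s}, the number of unknowns is
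$$
s(L+1)(N+1)\ge\tfrac12L\eta^2d\Delta\sigma=12\delta gd\Delta\sigma .
$$
By \eqref{eq:derivative}, after clearing denominators the coefficients are integers of size at most $e^{O(\sigma)+o(n)}=e^{o(n)}$. So Lemma~\ref{L_Siegel} gives a solution with $A_{ij}\in\cA(N,H)$ and $\log H=o(n)$. Put
$$
\Phi(z)=\sum_{i=1}^s\sum_{j=0}^Ly_iA_{ij}(z)e^{j\beta(z-1)}.
$$

\smallskip
\emph{Step 3: a non-zero derivative.} For each $n$ choose $j$ and $k$ such that the vector $(\alpha_{ijk})_{1\le i\le s}$ is non-zero. Since $\log H=o(n)$, these vectors define a non-zero element of $\cK^s$. The $y_i$ are linearly independent over $\cK$, so $\sum_i\alpha_{ijk}y_i\ne0$ for almost all $n$. The functions $e^{j\beta z}$ are linearly independent over $\C[z]$. Hence $\Phi\ne0$ for almost all $n$.

Let $\tau=\ord_1\Phi$. Apply Lemma~\ref{L_zero} to a maximal linearly independent subset of the boundedly many functions $A_{ij}(z)e^{j\beta z}$, with $V=\C\Phi$. This gives
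$$
\tau=o(n/\log n)=o(\sigma).
$$
The number
\begin{equation}\label{eq:gamma}
\gamma=\Phi^{(\tau)}(1)=\sum_{i,j}y_i\Big(\Big(\frac d{dz}+j\beta\Big)^\tau A_{ij}\Big)(1)
\end{equation}
is a non-zero element of $\Q(\beta)$.

\smallskip
\emph{Step 4: the upper bound.} By \eqref{eq:powers} and \eqref{eq:expand},
$$
P(\boldsymbol\xi)^L\Phi(z)=\sum_{l=0}^{g-1}\theta^l\Big(\sum_\nu y'_\nu G_{l\nu}(z)+\sum_{i,j}\varepsilon_{ijl}A_{ij}(z)e^{j\beta z}\Big).
$$
Lemma~\ref{L_small} gives $|G_{l\nu}^{(\tau)}(1)|\le e^{o(n)}\sigma^{-T_\nu}$, that is, $v(G_{l\nu}^{(\tau)}(1))\ge U-t_\nu$. With $T=0$, it also shows that the $\tau$-th derivative of $A_{ij}(z)e^{j\beta z}$ at $1$ has modulus at most $e^{o(n)}$. Since $v(y'_\nu)\ge t_\nu$ and $v(\varepsilon_{ijl})\ge U$, we obtain
\begin{equation}\label{eq:upper}
|\gamma|\le b^{-(t_0+\Delta-o(1))n}.
\end{equation}

\smallskip
\emph{Step 5: the lower bound.} The $y_i$ have a common denominator which is at most $b^{(t_0+cM+o(1))n}$. Also $N!\,u^\tau\le b^{(\eta\Delta+o(1))n}$. So by \eqref{eq:gamma} there is a positive integer
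$$
Q\le b^{(t_0+cM+\eta\Delta+o(1))n}
$$
such that $Q\gamma$ is an algebraic integer. Since $v(y_i)\ge t_0-\eta\Delta$, formula \eqref{eq:gamma} also shows that every conjugate of $\gamma$ has modulus at most $b^{-(t_0-\eta\Delta-o(1))n}$.

The norm of $Q\gamma$ from $\Q(\beta)$ to $\Q$ has modulus at least $1$. Using \eqref{eq:upper} for the given embedding, we get
$$
0\le(cM+\eta\Delta-\Delta)+(\delta-1)(cM+2\eta\Delta)\le\delta cM_0-\Delta/2 .
$$
This contradicts the choice of $\Delta$.
\end{proof}

\subsection{Words of low complexity}

\begin{lemma}\label{L_words}
Let $\xi$ be irrational, and let $C\ge1$ and $n\ge2$ be integers with $p(n,\xi)\le Cn$. Then there are integers $0\le i_1\le i_1'<i_2\le i_2'<\cdots$ and rational numbers $E_0,E_1,\dots$ and $F_1,F_2,\dots$ in $[0,1]$ with the following properties.
\begin{enumerate}
\item[(i)] The $E_k$ and $F_k$ together take at most $1+3C(b+1)$ distinct values. Each has denominator at most $b^{Cn+1}$.
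\item[(ii)] We have $i_k\ge\lfloor(k-1)/(3C)\rfloor\,n/4$ for all $k$.
\item[(iii)] For every $K\ge1$,
$$
\Big|\xi-\lfloor\xi\rfloor-E_0-\sum_{1\le k<K}\big(F_k(b^{-i_k}-b^{-i_k'})+E_kb^{-i_k'}\big)\Big|\le b^{-i_K}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p(m)=p(m,\xi)$. There are at least $n/3$ integers $m$ with $n/2\le m<n$, so one of them satisfies $p(m+1)-p(m)\le3C$. Fix it, and put $w_i=a_{i+1}\cdots a_{i+m}$ for $i\ge0$. Call a block of length $m$ \emph{special} if its occurrences are followed by at least two different digits. There are at most $3C$ special blocks. Call $i$ special if $w_i$ is.

If $w_i$ is not special, it determines $w_{i+1}$. So any $p(m)+1$ consecutive indices contain a special one. Otherwise the blocks $w_i$ would enter a cycle of non-special blocks, and $\xi$ would be rational.

Let $i_1$ be the least special index, and put $E_0=\sum_{i\le i_1}a_ib^{-i}$. Suppose that $i_k$ is defined, and let $\pi\le m$ be the least period of $w=w_{i_k}$. Let $l\ge0$ be maximal such that
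$$
w_{i_k}=w_{i_k+\pi}=\dots=w_{i_k+l\pi}.
$$
It is finite since $\xi$ is irrational. Put $i_k'=i_k+l\pi$, and let $i_{k+1}$ be the least special index greater than $i_k'$.

Let $F_k$ be the number in $[0,1]$ whose digits repeat the first $\pi$ digits of $w$ forever. Let $E_k$ be the number with the finite expansion $0.a_{i_k'+1}\cdots a_{i_{k+1}}$. The digits with indices in $(i_k,i_k']$ contribute $F_k(b^{-i_k}-b^{-i_k'})$ to $\xi$, and those with indices in $(i_k',i_{k+1}]$ contribute $E_kb^{-i_k'}$. This proves (iii).

The number $F_k$ depends only on $w$, and its denominator divides $b^\pi-1$. For $k\ge1$, the number $E_k$ depends only on $w$ and the digit $a_{i_k'+m+1}$. The denominators of all $E_k$ divide $b^{p(m)+1}$. This proves (i).

For (ii), suppose that $k<k'$ and $w_{i_{k'}}=w_{i_k}=w$. We claim that $g=i_{k'}-i_k'$ exceeds $m/2$. If not, then $g$ is a period of $w$ and $\pi+g\le m$, so $\pi$ divides $g$ by Lemma~\ref{L_FW}. The word $a_{i_k'+1}\cdots a_{i_k'+g+m}$ has period $g$ and begins with $w$. Hence it has period $\pi$, and so $w_{i_k'+\pi}=w$. This contradicts the maximality of $l$, and the claim follows. Among any $3C+1$ consecutive values of $k$, two give the same block. Therefore $i_{k+3C}-i_k>m/2\ge n/4$, which gives (ii).
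\end{proof}

\section{Proofs of Theorems \ref{T_HL} and \ref{T_changes}}

\begin{proof}[Proof of Theorem \ref{T_HL}]
Choose an integer $C$ and an infinite set $\cN$ of integers $n\ge2$ such that $p(n,\xi_i)\le Cn$ for all $i$ and all $n\in\cN$. Apply Lemma~\ref{L_words} to each $\xi_i$ and each $n\in\cN$.

For each $n$, list all the values $E_k$ and $F_k$ which occur as $B_{1,n},\dots,B_{D,n}$, where $D=r(1+3C(b+1))$ and repetitions are allowed. They have a common denominator which is at most $b^{cn}$, with $c=D(C+1)$. For fixed $\xi_i$ and $k$, the position of $E_k$ in this list is the same for almost all $n$. So the sequence $E_k$ equals one of $B_1,\dots,B_D$. The same holds for $F_k$.

Now consider the sequences $b^{-i_k}$ and $b^{-i_k'}$, for all $k$ and all $\xi_i$. Those with $v=0$ belong to $\cK$. Let the $x_j$ be those with $0<v<\infty$. By Lemma~\ref{L_words}(ii), the value of $v$ grows at least linearly with $k$. So we have a frame.

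Given $t\ge0$, choose $K$ with $\lfloor(K-1)/(3C)\rfloor\ge4t$. In Lemma~\ref{L_words}(iii), discard the terms whose power of $b$ has $v>t$. What remains is an approximation $y\in W(t,1)$ with $v(\xi_i-y)\ge t$. Thus every $\xi_i$ is expandable, and Proposition~\ref{P_main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_changes}]
Suppose that $\nbdc(n,\xi)\le C\log n$ for infinitely many $n$. Let $m_i$ be the number of changes in $(2^i,2^{i+1}]$. Then $\sum_{i<I}m_i\le CI$ for infinitely many $I$.

We claim that for every $J\ge1$ there are arbitrarily large $i$ with
\begin{equation}\label{eq:maximal}
m_i+\dots+m_{i+j-1}\le2Cj\qquad(1\le j\le J).
\end{equation}
Otherwise every $i\ge i_0$ begins an interval of length at most $J$ on which the average of the $m_i$ exceeds $2C$. Placing such intervals end to end gives $\sum_{i<I}m_i\ge2C(I-i_0-J)$ for all $I$, a contradiction.

Choose an increasing sequence $i(J)$ satisfying \eqref{eq:maximal}, and put $\cN=\{2^{i(J)}:J\ge1\}$. For $n\in\cN$ let $B_{1,n}=r(n)-\lfloor\xi\rfloor$, which has denominator at most $b^{2n}$. Let $e_{l,n}$ be the $l$-th change greater than $n$, and put $x_l=(b^{-e_{l,n}})_n$. By \eqref{eq:maximal}, $v(x_l)\ge2^j$ whenever $0\le j<l/(2C)$. So $B_1$ and those $x_l$ with $v(x_l)<\infty$ form a frame, and \eqref{eq:changes} shows that $\xi$ is expandable in it. Since $e^\beta$ is algebraic over $\Q(\xi)$, this contradicts Proposition~\ref{P_main}.
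\end{proof}

\section{Preparations for proving Theorem \ref{T_rate}}

In this section and the next, $\beta$ is rational and $\xi=e^\beta$. No ultrafilter is used, and implied constants depend only on $\beta$ and $b$.

Let $h=(h_1,\dots,h_m)$ be a vector of positive integers with
\begin{equation}\label{eq:separation}
h_{i+1}\ge8mh_i\qquad(1\le i<m).
\end{equation}
For $P>0$ put $\cS=\{\lambda\in\Z_{\ge0}^m:h\cdot\lambda\le P\}$. We use multi-index notation, with $|\lambda|=\sum\lambda_i$. The \emph{leading exponent} of a non-zero polynomial in $X_1,\dots,X_m$ is its largest exponent in the lexicographic order.

\begin{lemma}\label{L_rank}
Let $F_1,\dots,F_\rho\in\Q[X_1,\dots,X_m]$ be homogeneous polynomials with exponents in $\cS$ and with distinct leading exponents. Let $r\in(\Q^*)^m$. Then the matrix
$$
\big((\partial^\gamma F_\nu)(r)\big)_{h\cdot\gamma\le P/4,\ 1\le\nu\le\rho}
$$
has rank at least $25^{-m}\rho$.
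\end{lemma}

\begin{proof}
Put $M_i=P/(8mh_i)$. For $\lambda\in\cS$, the integers $\lfloor\lambda_i/M_i\rfloor$ have sum at most $8m$. So the vector of these integers takes at most $\binom{9m}m\le25^m$ values. Hence at least $25^{-m}\rho$ of the leading exponents lie in one box with sides $M_1,\dots,M_m$.

Let $F$ be a non-trivial linear combination of the corresponding $F_\nu$. It suffices to show that $(\partial^\gamma F)(r)\ne0$ for some $\gamma$ with $\gamma_i\le2M_i$ for all $i$, because such a $\gamma$ has $h\cdot\gamma\le P/4$. Suppose that there is none.

Let $\lambda$ be the leading exponent of one of these $F_\nu$, and $\lambda'$ any exponent of it. By homogeneity and \eqref{eq:separation},
$$
0\le\lambda_1-\lambda_1'\le\sum_{i\ge2}\lambda_i'\le M_1 .
$$
So the exponents of $X_1$ in $F$ lie in an interval of length $2M_1$. A non-zero polynomial in one variable with at most $t$ terms has no zero of order $t$ outside the origin. It follows that every coefficient of $F$, viewed as a polynomial in $X_1$, is annihilated at $(r_2,\dots,r_m)$ by all derivatives with $\gamma_i\le2M_i$ for $i\ge2$.

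The leading coefficient is a non-trivial combination of homogeneous polynomials in $X_2,\dots,X_m$. Their leading exponents are distinct and lie in a box with sides $M_2,\dots,M_m$. So we may repeat the argument with $X_2,\dots,X_m$ in turn. At the end we find that a non-zero constant vanishes, which is absurd.
\end{proof}

\begin{proposition}\label{P_Ridout}
Let $Y$ be sufficiently large in terms of $\beta$ and $b$. Put
$$
m=\lfloor(\log\log Y)/10\rfloor,\qquad\varepsilon=32/m .
$$
Then there are no integers $h_1,\dots,h_m$ in $[Y,Ye^{\sqrt{\log Y}}]$ satisfying \eqref{eq:separation} for which there exist numbers $r_i$ with
$$
(b-1)b^{h_i}r_i\in\Z,\qquad|\xi-r_i|\le b^{-(1+\varepsilon)h_i}\qquad(1\le i\le m).
$$
\end{proposition}

\begin{proof}
Suppose that such numbers exist. For large $Y$ we have $\varepsilon\le1$ and $r_i\ne0$. Put
$$
P=m^2h_m,\qquad U=(1+\varepsilon/2)P,\qquad L=\lfloor P/h_1\rfloor .
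$$
Define $\sigma>1$ by $\sigma^\sigma=b^P$, and put
$$
N=\lfloor\varepsilon\sigma/8\rfloor,\qquad w=\lfloor\varepsilon\sigma/16\rfloor,\qquad
T_\gamma=\Big\lfloor\frac\sigma P\big(U-(1+\varepsilon)h\cdot\gamma\big)_+\Big\rfloor .
$$
Then $|\lambda|\le L$ on $\cS$, and $T_\gamma\le2\sigma$. As $Y\to\infty$ we have
\begin{equation}\label{eq:sizes}
\sigma=Y^{1+o(1)},\qquad\log L\ll\sqrt{\log Y},\qquad\#\cS\le(L+1)^m=Y^{o(1)}.
\end{equation}

We seek $A_\lambda(z)=\sum_{k\le N}\alpha_{\lambda k}z^k/k!$ for $\lambda\in\cS$, with integers $\alpha_{\lambda k}$ not all zero, such that
$$
G_\gamma(z)=\sum_{\lambda\in\cS}\binom\lambda\gamma A_\lambda(z)e^{|\lambda|\beta z}
$$
satisfies $\ord_0G_\gamma\ge T_\gamma$ for all $\gamma\in\cS$. To count the equations, note that
$$
U+(1+\varepsilon)\sum_ih_i\le U+4h_m\le(1+\varepsilon)P .
$$
Comparing sums with integrals over unit cubes, we get
\begin{align*}
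\sum_\gamma T_\gamma&\le\frac{(1+\varepsilon)\sigma}P\int_{x\ge0}(P-h\cdot x)_+\,dx\\
&=\frac{(1+\varepsilon)\sigma}{m+1}\cdot\frac{P^m}{m!\,h_1\cdots h_m}\le\frac{2\sigma}m\#\cS .
\end{align*}
The number of unknowns is $(N+1)\#\cS\ge(4\sigma/m)\#\cS$. By \eqref{eq:derivative}, \eqref{eq:sizes} and Lemma~\ref{L_Siegel}, there is a solution with $A_\lambda\in\cA(N,H)$ and $\log H\ll\sigma\log L$.

Put $r=(r_1,\dots,r_m)$ and
$$
\Phi_\gamma(z)=\sum_{\lambda\in\cS}\binom\lambda\gamma r^{\lambda-\gamma}A_\lambda(z)e^{|\lambda|\beta(z-1)}.
$$
Taylor's formula at the point $(\xi,\dots,\xi)$ gives
$$
\Phi_\gamma(z)=\sum_{\gamma'\in\cS,\ \gamma'\ge\gamma}\binom{\gamma'}\gamma\xi^{-|\gamma'|}G_{\gamma'}(z)\prod_{i=1}^m(r_i-\xi)^{\gamma_i'-\gamma_i}.
$$
Let $0\le\tau\le w$. By Lemma~\ref{L_small},
$$
|G_{\gamma'}^{(\tau)}(1)|\le e^{O(\sigma\log L)}\,b^{\,\varepsilon P/16-U+(1+\varepsilon)h\cdot\gamma'},
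$$
and hence
$$
|\Phi_\gamma^{(\tau)}(1)|\le e^{O(\sigma\log L)}\,b^{\,\varepsilon P/16-U+(1+\varepsilon)h\cdot\gamma}.
$$
The number $N!\,u^\tau(b-1)^Lb^{P-h\cdot\gamma}\Phi_\gamma^{(\tau)}(1)$ is an integer, and $N!\le\sigma^N\le b^{\varepsilon P/8}$. If $h\cdot\gamma\le P/4$, this integer has modulus at most
$$
e^{O(\sigma\log L)}\,b^{\,\varepsilon P(1/8+1/16-1/2+1/4)}=e^{O(\sigma\log L)}\,b^{-\varepsilon P/16}.
$$
This is less than $1$, because $\sigma\log L\ll P/\sqrt{\log Y}=o(\varepsilon P)$. Therefore
\begin{equation}\label{eq:vanish}
\ord_1\Phi_\gamma\ge w\qquad\text{whenever }h\cdot\gamma\le P/4 .
\end{equation}

For each $j$, take the reduced echelon basis of the space spanned by the polynomials $\sum_{|\lambda|=j}\alpha_{\lambda k}X^\lambda$, $0\le k\le N$. Let $F_1,\dots,F_\rho$ be the union of these bases, with leading exponents $\lambda^{(1)},\dots,\lambda^{(\rho)}$. Then $1\le\rho\le\#\cS$ and
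$$
\sum_\lambda A_\lambda(z)X^\lambda=\sum_{\nu=1}^\rho A_{\lambda^{(\nu)}}(z)F_\nu(X).
$$
The polynomials $A_{\lambda^{(\nu)}}$ belonging to one degree $j$ are linearly independent, as they are the pivot columns of the matrix $(\alpha_{\lambda k})_{k,\,|\lambda|=j}$. So the functions $f_\nu=A_{\lambda^{(\nu)}}(z)e^{|\lambda^{(\nu)}|\beta z}$ are linearly independent over $\C$. Moreover,
$$
\Phi_\gamma=\frac1{\gamma!}\sum_{\nu=1}^\rho\xi^{-|\lambda^{(\nu)}|}(\partial^\gamma F_\nu)(r)\,f_\nu .
$$
By Lemma~\ref{L_rank}, the functions in \eqref{eq:vanish} span a space of dimension at least $25^{-m}\rho$. Now Lemma~\ref{L_zero} and \eqref{eq:sizes} give
$$
25^{-m}(w-\rho)\ll\frac{\sigma}{\sqrt{\log Y}} .
$$
But $w-\rho\gg\sigma/m$ and $25^m\le(\log Y)^{1/3}$. This is a contradiction for large $Y$.
\end{proof}

\section{Proof of Theorem \ref{T_rate}}

Let $n_1<n_2<\cdots$ be the changes of $\xi$. The expansions of $\xi$ and $r(n_j)$ agree up to the index $n_{j+1}$. Hence
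$$
(b-1)b^{n_j}r(n_j)\in\Z,\qquad|\xi-r(n_j)|\le b^{-n_{j+1}}.
$$
By Lemma~\ref{L_measure}, we have $n_{j+1}\le3n_j$ for all large $j$.

Let $Y$ be large, and let $m$ and $\varepsilon$ be as in Proposition~\ref{P_Ridout}. Put $I(Y)=[Y,Ye^{\sqrt{\log Y}})$. Then
$$
\sum_{n_j\in I(Y)}\log(n_{j+1}/n_j)\ge\sqrt{\log Y}-\log3 .
$$
Call $n_j\in I(Y)$ \emph{exceptional} if $n_{j+1}\ge(1+\varepsilon)n_j$. By Proposition~\ref{P_Ridout} and a greedy choice, the exceptional $n_j$ lie in fewer than $m$ intervals of the form $[h,8mh)$. So they contribute at most $m\log(24m)$ to the sum. Every other term is at most $\varepsilon$. Thus, for large $Y$, the interval $I(Y)$ contains at least
$$
\frac{\sqrt{\log Y}}{2\varepsilon}=\frac m{64}\sqrt{\log Y}
$$
changes.

For large $n$, we can place disjoint intervals $I(Y)$ end to end in $[\sqrt n,n]$ so that the numbers $\sqrt{\log Y}$ have sum at least $(\log n)/3$. For each of these intervals, $m\ge(\log\log n)/11$. Therefore
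$$
\nbdc(n,\xi)\ge\frac{(\log n)(\log\log n)}{64\cdot33}\ge\frac{(\log n)(\log\log n)}{2500},
$$
which proves the theorem. \qed

\section{Comments}

The proof of Theorem~\ref{T_complexity} gives no rate of growth for $p(n,\xi)/n$. The bound of Theorem~\ref{T_rate} is still far below the expected linear growth.

Two properties of the exponential function were used. First, the factorials in its Taylor series make the heights of the auxiliary polynomials smaller, by a logarithmic factor, than the precision obtained. This is what makes Lemma~\ref{L_zero} strong enough. Second, differentiation does not mix the functions $e^{j\beta z}$. Because of this, the number \eqref{eq:gamma} involves only the $y_i$, and not their products with powers of $\xi$.

The first property fails for logarithms. The second fails for general $E$-functions. The argument also needs $\xi$ to be algebraic over the field generated by a single exponential. So our results do not cover $\pi$, $\log2$, the Bessel value $J_0(1)$ or $e+e^{\sqrt2}$.

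\begin{thebibliography}{99}

\bibitem{Ad} B. Adamczewski, \emph{On the expansion of some exponential periods in an integer base}, Math. Ann. 346 (2010), 107--116.

\bibitem{AB} B. Adamczewski and Y. Bugeaud, \emph{On the complexity of algebraic numbers I. Expansions in integer bases}, Ann. of Math. 165 (2007), 547--565.

\bibitem{Bac} F. Baccetti, \emph{The Skolem problem in arbitrary order and positivity for simple recurrences}, arXiv:2612.33319.

\bibitem{BBCP} D. H. Bailey, J. M. Borwein, R. E. Crandall and C. Pomerance, \emph{On the binary expansions of algebraic numbers}, J. Th\'eor. Nombres Bordeaux 16 (2004), 487--518.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem{BuTM} Y. Bugeaud, \emph{On the rational approximation to the Thue--Morse--Mahler numbers}, Ann. Inst. Fourier 61 (2011), 2065--2076.

\bibitem{BE} Y. Bugeaud and J.-H. Evertse, \emph{On two notions of complexity of algebraic numbers}, Acta Arith. 133 (2008), 221--250.

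\bibitem{BKK} Y. Bugeaud, H. Kaneko and D. H. Kim, \emph{On the irrationality exponent of real numbers with low complexity expansion}, preprint, 2025.

\bibitem{BK} Y. Bugeaud and D. H. Kim, \emph{On the $b$-ary expansions of $\log(1+\frac1a)$ and $e$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 17 (2017), 931--947.

\bibitem{Bund} P. Bundschuh, \emph{Irrationalit\"atsma{\ss}e f\"ur $e^a$, $a\ne0$ rational oder Liouville-Zahl}, Math. Ann. 192 (1971), 229--242.

\bibitem{Chud} G. V. Chudnovsky, \emph{On some applications of Diophantine approximations}, Proc. Nat. Acad. Sci. U.S.A. 81 (1984), 1926--1930.

\bibitem{Cob} A. Cobham, \emph{Uniform tag sequences}, Math. Systems Theory 6 (1972), 164--192.

\bibitem{CZ} P. Corvaja and U. Zannier, \emph{A subspace theorem approach to integral points on curves}, C. R. Math. Acad. Sci. Paris 334 (2002), 267--271.

\bibitem{Fer} S. Ferenczi, \emph{Rank and symbolic complexity}, Ergodic Theory Dynam. Systems 16 (1996), 663--682.

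\bibitem{FM} S. Ferenczi and C. Mauduit, \emph{Transcendence of numbers with a low complexity expansion}, J. Number Theory 67 (1997), 146--161.

\bibitem{FW} N. J. Fine and H. S. Wilf, \emph{Uniqueness theorems for periodic functions}, Proc. Amer. Math. Soc. 16 (1965), 109--114.

\bibitem{OAI} OpenAI, \emph{The irrationality exponent of $\pi$ is $2$}, preprint, 2026.

\bibitem{Rid} D. Ridout, \emph{Rational approximations to algebraic numbers}, Mathematika 4 (1957), 125--131.

\bibitem{RR} A. Robinson and P. Roquette, \emph{On the finiteness theorem of Siegel and Mahler concerning Diophantine equations}, J. Number Theory 7 (1975), 121--176.

\bibitem{Roth} K. F. Roth, \emph{Rational approximations to algebraic numbers}, Mathematika 2 (1955), 1--20.

\bibitem{Shid} A. B. Shidlovskii, \emph{Transcendental Numbers}, de Gruyter, 1989.

\bibitem{Rpi1} \emph{The base-$b$ irrationality exponent of $\pi$ is one}, arXiv:2612.06532.

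\bibitem{Rpi2} \emph{Ridout's theorem for $\pi$}, arXiv:2612.11441.

\end{thebibliography}

\end{document}
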